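\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\la{\lambda}
\def\om{\omega}
\def\ep{\varepsilon}
\def\ff{{\mathcal F}}
\def\poset{{\mathbb P}}
\def\su{\subseteq}
\def\sm{\setminus}
\def\res{\mathord{\upharpoonright}}
\def\cat{{}^\frown}
\def\proof{\par\noindent Proof\par\noindent}
\def\qed{\par\noindent QED\par\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\begin{center}
{\large Universal Triangle-Free Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small \tableofcontents}

\begin{center} Abstract \end{center}

A triangle-free graph is universal iff it contains an induced copy of
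every triangle-free graph of its own size. The continuum hypothesis
gives such a graph on $\om_1$. For arbitrary graphs Shelah proved that
a universal one can exist when the continuum hypothesis fails, but for
triangle-free graphs only small universal families had been obtained.
We prove that it is consistent, with the continuum arbitrarily large,
that there is a universal triangle-free graph on $\om_1$. The same
holds at $\mu^+<2^\mu$ for any regular $\mu$, and for $K_n$-free
graphs. In fact, in our model every finite set of forbidden patterns is
omitted by a function $F:\mu^+\times\mu^+\to\mu^+$ such that each $G$
omitting the same patterns has the form
$$G(x,y)=F(h(x),h(y)).$$
We also show that infinite sets of patterns cannot be allowed, and that
in our model there is no universal triangle-free graph in any regular
cardinal strictly between $\mu^+$ and $2^\mu$.

\section{Introduction}

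\begin{define}\label{defuniv}
Let $\la$ be an infinite cardinal. A pattern is a function
$\pi:n\times n\to\la$, where $2\leq n<\om$, such that for $i\neq j$ at
least one of $\pi(i,j)$, $\pi(j,i)$ is nonzero. A function
$G:X\times X\to\la$ omits a set $\ff$ of patterns iff there are no
$\pi\in\ff$ and one-to-one $h$ with $\pi(i,j)=G(h(i),h(j))$ for all
$i,j$.

A function $F:\la\times\la\to\la$ is $\ff$-universal iff it omits $\ff$
and for each $G:\la\times\la\to\la$ omitting $\ff$ there is a
one-to-one $h:\la\to\la$ with
$$G(x,y)=F(h(x),h(y))\mbox{ for all }x,y.$$
\end{define}

When $\ff$ is empty these are the universal functions of
Sierpi\'nski, which are studied by Larson, Miller, Stepr\=ans and Weiss
\cite{lmsw} and by Shelah and Stepr\=ans \cite{shst}. They exist when
$2^{<\la}=\la$, as do universal models of all countable theories if
$\la$ is also uncountable. The basic problem is to find out which
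universal objects can exist without this cardinal arithmetic.

Shelah proved that the failure of CH is consistent with a universal
linear order on $\om_1$ \cite{sh100} and with a universal graph on
$\om_1$ \cite{sh175}. In \cite{sh175a} he extended the result on graphs
to larger cardinals. Mekler \cite{mekler} treated the classes of
relational structures which have amalgamation for ${\mathcal P}^-(3)$
diagrams. Some restriction on the class is needed, since Kojman and
Shelah \cite{kjsh} found an $\aleph_0$-categorical theory which has a
universal model of size $\om_1$ only under CH.

Triangle-free graphs are the simplest class which Mekler's theorem does
not cover: three edges can amalgamate to a triangle. A countable
universal one was constructed by Henson \cite{henson}. For
$\mu=\mu^{<\mu}$, Shelah \cite{sh457} and D\v{z}amonja and Shelah
\cite{djsh} obtained models in which $2^\mu$ is large and $\mu^{++}$
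triangle-free graphs of size $\mu^+$ are jointly universal. This left
the problem of whether one graph can suffice, and as far as we know it
has remained open even for $\mu=\om$. We show that one graph can
suffice, for every such $\mu$.

The outline of our forcing comes from \cite{sh175a} and \cite{mekler}.
We add a generic structure together with embeddings into it. The
embeddings have almost disjoint ranges, and the image of a point lies
above the part of the forcing which decides the properties of that
point. The ranges are kept apart as in Baumgartner \cite{baum}. The
difficulty with triangles is that an embedding may dictate an edge
between two points which already have a common neighbor outside its
range. To deal with this we attach to each finite set of points a lower
bound for the common neighbors below it, and we make the embeddings
preserve these bounds exactly. The effect of an outside point on a
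range can then be imitated by small ordinals in the graph being
embedded.

In section \ref{patterns} we pass between functions and relational
structures and define the bounds. In section \ref{order} we describe
the forcing, and in section \ref{chain} we prove its chain condition.

In section \ref{main} we prove the main result, Theorem \ref{mainthm}:
it is consistent with $2^\mu>\mu^+$ that there is an $\ff$-universal
function on $\mu^+$ for every finite $\ff$. This gives universal
$K_n$-free graphs, and universal members of every free amalgamation
class defined by finitely many constraints in a finite binary language.

In section \ref{non} we prove two nonexistence results. There is a
countable set $\ff$ of colored triangles for which an $\ff$-universal
function on $\om_1$ implies CH. Also, no ccc forcing over a model of CH
gives a universal triangle-free graph on $\om_2<2^\om$.

\section{Functions with Forbidden Patterns}\label{patterns}

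A relational structure is irreducible iff any two distinct points of it
occur together in some relation.

\begin{prop}\label{structures}
Suppose there is an $\ff$-universal function on $\la$ for every finite
$\ff$. Fix a finite language of unary and binary relations and finitely
many finite irreducible structures. If there are structures of size
$\la$ with no induced copy of any of them, then one of these structures
is universal for the others.
\end{prop}
\proof
Code sets of relation symbols by natural numbers, with $0$ coding the
empty set. A structure becomes a function $G$, where $G(x,x)$ codes the
relations true of $x$ or of $(x,x)$, and $G(x,y)$ for $x\neq y$ codes
those true of $(x,y)$. The forbidden structures with at least two
points become a finite set $\ff$ of patterns.

Let $F$ be $\ff$-universal. Keep the points $x$ for which $F(x,x)$
codes an allowed one-point structure. For distinct $x,y$ decode
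$F(x,y)$ and $F(y,x)$ if both code sets of binary symbols, and
otherwise put no relation between $x$ and $y$. A forbidden structure in
the result would give a member of $\ff$ in $F$. Every embedding of a
coded structure into $F$ is an embedding into the result.
\qed

We call $\ff$ \emph{sparse} iff each ordinal occurs on the diagonal of
only finitely many members of $\ff$.

\begin{prop}\label{single}
There is a sparse set of patterns $\ff$ such that, in any extension
preserving $\la$, an $\ff$-universal function gives an $\ff'$-universal
function for every finite $\ff'$.
\end{prop}
\proof
List the finite sets of patterns as $\ff_i$ for $i<\la$, and fix a
pairing function on $\la$. Let $G^i$ be obtained from $G$ by changing
each diagonal value $v$ to $\langle i,v\rangle$. Put
$\ff=\{\pi^i: i<\la,\ \pi\in\ff_i\}$. If $G$ omits $\ff_i$, then $G^i$
omits $\ff$. So given an $\ff$-universal function, restrict it to the
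points whose diagonal value has first coordinate $i$, and undo the
change.
\qed

Until the end of section \ref{main} we fix this sparse $\ff$.

\begin{define}\label{defdemand}
Let $G:X\times X\to\la$.
\begin{itemize}
\item The type of a one-to-one tuple $c=(c_0,\ldots,c_{k-1})$ is the
function $(i,j)\mapsto G(c_i,c_j)$. The tuple and its type are critical
iff this is the type of a one-to-one tuple in some member of $\ff$. Two
points are adjacent iff they form a critical pair.
\item A demand is a nonempty finite set $d$ of pairs $(x,\tau)$ such
that, for some $k\geq1$ depending only on $d$, each $\tau$ is a critical
type of length $k+1$ with $\tau(k,k)=G(x,x)$. These $x$ are the points
of $d$. The demand is on $a$ iff its points belong to $a$.
\item A tuple $c$ meets $d$ iff $c\cat x$ is one-to-one and has type
$\tau$ for every $(x,\tau)\in d$.
\end{itemize}
\end{define}

For triangle-free graphs the reader may think of a demand as a request
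for a common neighbor of finitely many vertices.

Subtuples and rearrangements of critical tuples are critical. If
$G(x,y)=G(y,x)=0$, then $x$ and $y$ are not adjacent. Since $\ff$ is
sparse, there are only finitely many demands on a finite set.

Now suppose $G:\la\times\la\to\la$. If some tuple meets $d$, let
$\rho_G(d)$ be the least value of $\max c$ for such a tuple $c$, and
call the lexicographically first tuple achieving it the \emph{witness}
of $d$. If no tuple meets $d$, put $\rho_G(d)=\infty$, which is larger
than every ordinal. For finite $a\su\la$ let $a^+$ be the finite set
consisting of $a$ and the entries of the witnesses of all demands on
$a$.

Given $g:E\to\la$ we define the functions $u$ and $\rho$ \emph{copied
from $G$ along $g$} by
$$u(x,y)=\left\{\begin{array}{ll}
0 & \mbox{ if } x\neq y \mbox{ and } g(x)=g(y),\\
G(g(x),g(y)) & \mbox{ otherwise,}
\end{array}\right.$$
and, for a demand $d$ on $E$,
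$$\rho(d)=\rho_G(g[d])\quad\mbox{ where }\quad
g[d]=\{(g(x),\tau):(x,\tau)\in d\}.$$
The map $g$ is one-to-one on each $u$-critical tuple and preserves its
type. Hence $u$ omits $\ff$ if $G$ does, and $g[c]$ meets $g[d]$
whenever $c$ meets $d$.

\section{The Partial Order}\label{order}

Assume that $\mu^{<\mu}=\mu$ and $\la=\mu^+$. A set is \emph{small} iff
it has size less than $\mu$. In the main case $\mu=\om$ this means
finite.

We define partial orders $\poset_\eta$ by recursion on $\eta$. The
definition of $\poset_\eta$ uses the following objects for each
$\xi<\eta$:
\begin{itemize}
\item a $\poset_\xi$-name $G_\xi$ for a function from $\la\times\la$ to
$\la$ which omits $\ff$;
\item for each nonempty finite $a\su\la$, a maximal antichain
$W_\xi(a)\su\poset_\xi$ whose members decide $G_\xi\res(a\times a)$,
which demands on $a$ have witnesses, and what the witnesses are;
\item an unbounded set $B_\xi\su\la$, and sets $K_\xi(\ga)\su\xi+1$ for
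$\ga<\la$.
\end{itemize}
Each condition $w$ will have a set $X^w\su\la$ of points and a set
$S^w$ of indices. We require the following.
\begin{itemize}
\item[(K1)] $K_\xi(\ga)$ contains $\xi$ and increases with $\ga$. If
$\zeta\in K_\xi(\ga)$, then $K_\zeta(\ga)\su K_\xi(\ga)$.
\item[(K2)] If $x\in B_\xi$, $a\su x$ and $w\in W_\xi(a)$, then
$X^w\su x$ and $S^w\su K_\xi(x)$. Moreover $w$ forces that $a^+$ and
$G_\xi[a\times a]$ are subsets of $x$.
\item[(K3)] For all $\xi,\zeta<\eta$ there is $\ep(\xi,\zeta)<\la$ such
that each $z\geq\ep(\xi,\zeta)$ belongs to $B_\iota$ for at most one
$\iota\in K_\xi(z)\cup K_\zeta(z)$.
\item[(K4)] The set
$N_\xi=\{z: z\in B_\iota\mbox{ for some }\iota\in K_\xi(z)\}$ is
nonstationary.
\end{itemize}
Lemma \ref{continue} will show that these requirements can be met. By
(K3) the set $B_\xi\cap B_\zeta$ is bounded when $\xi\neq\zeta$.

We say that $p$ \emph{knows $a$ at $\xi$} iff $p$ extends a member of
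$W_\xi(a)$. It is \emph{informed about $A$ at $\xi$} iff for every
nonempty finite $a\su A$ it knows $a$ and all nonempty subsets of $a^+$
at $\xi$. Statements about $G_\xi$ in the next definition refer to the
values decided in this way.

\begin{define}\label{defposet}
A condition $p\in\poset_\eta$ consists of the following.
\begin{enumerate}
\item[(1)] A small set $X\su\la$ and a function $u:X\times X\to\la$
which omits $\ff$ and satisfies $u(x,y)\leq\max\{x,y\}$.
\item[(2)] A function $\rho$ defined on all demands on $X$. The value
$\rho(d)$ is $\infty$ or an ordinal no larger than the largest point of
$d$. If $c$ meets $d$ and lies below all points of $d$, then
$\rho(d)\leq\max c$.
\item[(3)] A small set $S\su\eta$, and for each $\xi\in S$ a set
$D_\xi\su X\cap B_\xi$ and a map $g_\xi:D_\xi\to\la$ with
$g_\xi(x)<x$. We require that $p$ is informed about $g_\xi[D_\xi]$ at
$\xi$, and that on $D_\xi$ the functions $u$ and $\rho$ are copied from
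$G_\xi$ along $g_\xi$.
\item[(4)] For some pairs of distinct $\xi,\zeta\in S$, a small set
$I\{\xi,\zeta\}$ with
$$D_\xi\cap D_\zeta\su I\{\xi,\zeta\}\su B_\xi\cap B_\zeta.$$
\item[(5)] For some $\xi\in S$ and $y\in X\sm D_\xi$, a small set
$J_\xi(y)\su y$ which contains every $x\in D_\xi\cap y$ adjacent to $y$.
\item[(6)] For some $\xi\in S$ and nonempty increasing tuples $c$ from
$X$ with $\max c\notin D_\xi$, a small family $\Sigma_\xi(c)$ of small
sets of tuples. These tuples have the length of $c$ and entries at most
$\max c$. Each nonempty finite subfamily has nonempty intersection.

Whenever $x\in D_\xi$ is above $c$ and $c\cat x$ is critical, there is
$Y\in\Sigma_\xi(c)$ with this property: for every $e\in Y$, $p$ knows
the set of entries of $e\cat g_\xi(x)$ at $\xi$, and this tuple is
one-to-one and has in $G_\xi$ the type that $c\cat x$ has in $u$.
\end{enumerate}
Define $p\leq q$ iff $X^p\supseteq X^q$, $S^p\supseteq S^q$, the
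functions $u,\rho,I,J,\Sigma$ of $p$ extend those of $q$, and
$g_\xi^p\res X^q=g_\xi^q$ for every $\xi\in S^q$.
\end{define}

Thus $p\leq q$ implies $D^p_\xi\cap X^q=D^q_\xi$ for $\xi\in S^q$. The
generic map $g_\xi$ will be onto $\la$, and any right inverse of it
will embed $G_\xi$.

We call the values of $I$, $J$ and $\Sigma$ \emph{promises}, and we
call $(D_\xi,g_\xi,J_\xi,\Sigma_\xi)$ the \emph{$\xi$-part} of $p$. We
often use the fact that clauses (3), (5) and (6) remain true at $\xi$
if the $\xi$-part is kept fixed and the rest of $p$ is extended.

There are two ways to restrict a condition. We get $p\res\xi$ by
deleting everything which involves an index $\geq\xi$. We get $p[\ga]$
by deleting the points $\geq\ga$, together with those $J_\xi(y)$ and
$\Sigma_\xi(c)$ for which $y$ or an entry of $c$ is deleted. In
$p[\ga]$ the set $S$ and the function $I$ are unchanged.

\begin{lemma}\label{basic}
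\begin{enumerate}
\item[(a)] The union of a decreasing sequence of fewer than $\mu$
conditions is a condition extending them all.
\item[(b)] If $\xi\leq\eta$, $p\in\poset_\eta$, $r\in\poset_\xi$ and
$r\leq p\res\xi$, then the union of $r$ and $p$ is a condition
extending both. Hence $\poset_\xi$ is a complete suborder of
$\poset_\eta$.
\item[(c)] If $p$ is a condition, then so is $p[\ga]$, and
$p\leq p[\ga]$.
\item[(d)] Suppose $r\in\poset_\eta$, $\xi<\eta$, $z\in B_\xi$,
$X^r\su z$, and $A\su z$ is small. Then there is $r'\leq r$ with
$X^{r'}\su z$ which is informed about $A$ at $\xi$ and has the same
$\zeta$-part as $r$ for each $\zeta\in S^r\sm(K_\xi(z)\cap\xi)$.
\end{enumerate}
\end{lemma}
\proof
For (a), note that $\mu$ is regular and that each instance of a clause
concerns finitely many points and promises. For (b), only clause (4)
for $\zeta<\xi\leq\iota$ needs checking. It holds because
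$D^r_\zeta\cap D^p_\iota=D^p_\zeta\cap D^p_\iota$.

Consider an instance of clause (3) or (6) at an index $\zeta$, and let
$x$ be the largest point of $D_\zeta$ involved. By (K2), each set which
has to be known is a subset of $x$. So the antichain member $w$ through
which it is known satisfies
\begin{equation}\tag{$*$}
X^w\su x\quad\mbox{ and }\quad S^w\su K_\zeta(x)\cap\zeta.
\end{equation}
If $p\leq w$ and $x\leq\ga$, it follows that $p[\ga]\leq w$. This
proves (c).

For (d), use (a) and (b) to find $t\leq r$ which is informed about $A$
at $\xi$. Put $K=K_\xi(z)\cap\xi$. Let $r'$ have the $X,u,\rho$ of
$t[z]$ and the index set $S^r\cup(S^t\cap K)$. Take its $\zeta$-part
from $t[z]$ if $\zeta\in K$, and from $r$ otherwise. Restrict $I^t$ to
the pairs of remaining indices.

Clauses (1), (2) and (4) are inherited from $t$. Since $r'\leq r$, the
other clauses hold at indices outside $K$. If $t\leq w$, $X^w\su z$ and
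$S^w\su K$, then $r'\leq w$. By $(*)$ and (K1) this gives the other
clauses at indices in $K$. By (K2) it also shows that $r'$ is informed
about $A$ at $\xi$.
\qed

\begin{lemma}\label{onto}
For $\xi<\eta$ and $\al<\la$, the conditions with
$\al\in g_\xi[D_\xi]$ are dense in $\poset_\eta$.
\end{lemma}
\proof
Given $p$, we may assume $\xi\in S^p$, adding an empty $\xi$-part if
necessary. By extending $p\res\xi$ we may also assume that $p$ is
informed about $g_\xi[D_\xi]\cup\{\al\}$ at $\xi$.

Take $z\in B_\xi$ above $\al$ and all points of $p$. Add $z$ to $X$ and
$D_\xi$, but to no other $D_\zeta$, and put $g_\xi(z)=\al$. Copy $u$
and $\rho$ from $G_\xi$ on the enlarged $D_\xi$, and let all other new
values be $0$. The bounds on the values follow from (K2).

A critical tuple containing $z$ lies in $D_\xi$, so $\ff$ is still
omitted. If $c$ meets a demand $d$ on $D_\xi$ which has $z$ as a point,
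then $c$ lies in $D_\xi$ and $\rho(d)\leq\max g_\xi[c]\leq\max c$. This
gives (2). No promise is affected, since $z$ is the largest point, lies
in only one $D_\zeta$, and is adjacent to nothing outside $D_\xi$.
\qed

A condition is \emph{full} iff $I$, $J$ and $\Sigma$ are defined at all
arguments allowed by (4)--(6), and all values of $I$ and $J$ are
subsets of $X$. The next lemma is the reason for having the function
$\rho$.

\begin{lemma}\label{full}
The full conditions are dense.
\end{lemma}
\proof
First add to $X$ all missing elements of the values of $I$ and $J$. Put
them in no $D_\xi$, and let all new values of $u$ and $\rho$ be $0$.
The new points are adjacent to nothing, so this is a condition. Give
each undefined $I\{\xi,\zeta\}$ and $J_\xi(y)$ the smallest value
allowed by (4) or (5).

Suppose that $\Sigma_\xi(c)$ is undefined. Let $T$ be the set of pairs
$(x,\tau)$ such that $x\in D_\xi$ is above $c$ and $c\cat x$ is
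critical of type $\tau$. Each nonempty finite $d\su T$ is a demand
which $c$ meets from below. By (2) and (3),
$$\rho_{G_\xi}(g_\xi[d])=\rho(d)\leq\max c.$$
So $g_\xi[d]$ has a witness $e_d$ with entries at most $\max c$, and
the condition decides $e_d$. Define
$$Y_v=\{e_d: v\in d\su T,\ d\mbox{ finite}\}\quad\mbox{ and }\quad
\Sigma_\xi(c)=\{Y_v:v\in T\}.$$
For nonempty finite $d\su T$ we have $e_d\in\bigcap_{v\in d}Y_v$. If
$(x,\tau)\in d$, then $e_d\cat g_\xi(x)$ has type $\tau$ in $G_\xi$.
Its entries lie in $a^+$, where $a$ is the set of points of $g_\xi[d]$,
so the condition knows the set of these entries. Thus (6) holds.
\qed

\section{The Chain Condition}\label{chain}

We amalgamate two conditions by adding the points of one of them to the
other in increasing order. The next lemma is a single step of this
process.

\begin{lemma}\label{onepoint}
Suppose $q$ is full, $z\in X^q$, $r\leq q[z]$ and $X^r\su z$. Suppose
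that $r$ and $q[z]$ have the same $\zeta$-part whenever
$z\in D^q_\zeta$, with at most one exception $\xi$. If there is an
exception, suppose that $r$ is informed about
$g^r_\xi[D^r_\xi]\cup\{g^q_\xi(z)\}$ at $\xi$.

Then $r$ and $q[z+1]$ have a common extension $t$ with
$X^t=X^r\cup\{z\}$, each of whose parts is the union of the
corresponding parts of $r$ and $q[z+1]$.
\end{lemma}
\proof
Let $Q=X^q\cap(z+1)$. If there is an exceptional $\xi$, let
$E=D^r_\xi\cup\{z\}$ and let $g$ extend $g^r_\xi$ by
$g(z)=g^q_\xi(z)$. Otherwise let $E=\emptyset$.

Define $u$ and $\rho$ by using $r$ on $X^r$, using $q$ on $Q$, and
copying from $G_\xi$ along $g$ on $E$. Give the value $0$ to each pair
or demand which lies in none of these three sets. By $(*)$, whatever
$q$ is required to know on behalf of points in $Q$ is known by $q[z]$,
and hence by $r$. So the three definitions agree where they overlap.
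The bounds on the values follow from (K2). Let $S^t=S^r$ and $I^t=I^r$,
and define the parts as in the statement. We must check that $t$ is a
condition.

We start with two observations.
\begin{enumerate}
\item[(i)] If $y\notin E$ is adjacent to $z$, then $y\in Q$.
\item[(ii)] If $y\in Q\sm E$, and $x\in E$ is below $y$ and adjacent to
it, then $x\in Q$.
\end{enumerate}
The first holds by the definition of $u$. For the second, $r$ carries
the promise $J^q_\xi(y)$, so $x\in J^q_\xi(y)\su X^q$. Together they
give:
\begin{enumerate}
\item[(iii)] If $c$ is a nonempty increasing tuple, $\max c\notin E$
and $c\cat z$ is critical, then $c$ lies in $Q$.
\end{enumerate}
Indeed, (i) applies to the entries outside $E$, and (ii) with
$y=\max c$ applies to the others.

\medskip
\noindent{\bf Claim.} Suppose $d$ is a demand on $E$ having $z$ as a
point, and $c$ meets $d$ and lies below all points of $d$. Then
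$r\res\xi$ forces that $g[d]$ is met in $G_\xi$ by a tuple with entries
at most $\max c$.
\medskip

We may assume that $c$ is increasing, by rearranging $c$ and the types
in $d$. Write $c=c^0\cat c^1$, where $c^1$ is the longest final segment
lying in $E$. If $c^0$ is empty, then $g[c]$ is as required.

Otherwise $c^0$ lies in $Q$ by (iii). So the promise $\Sigma_\xi(c^0)$
is made by $q$, and hence also by $r$. Let $x$ be an entry of $c^1$ or
a point of $d$. Then $x\in E$ is above $c^0$ and $c^0\cat x$ is
critical. Take $Y_x\in\Sigma_\xi(c^0)$ as in clause (6), using $r$ when
$x<z$ and $q$ when $x=z$. In both cases the facts stated in (6) are
forced by $r\res\xi$.

Choose $e$ in the intersection of the finitely many sets $Y_x$. For
each such $x$, the tuple $e\cat g(x)$ has the type of $c^0\cat x$. Also
$g$ preserves the types of critical tuples in $E$. A type is determined
by its restrictions to pairs, so for each point $x$ of $d$,
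$$e\cat g[c^1]\cat g(x)\mbox{ is one-to-one and has the type of }c\cat x.$$
Thus $e\cat g[c^1]$ meets $g[d]$. Its entries are at most $\max c$, and
the Claim is proved.

\medskip
Clause (1). A copy of a member of $\ff$ which is not inside $X^r$ can
be listed as $c\cat z$. Let $\tau$ be its type. If $E=\emptyset$, then
the copy lies in $Q$ by (i), which is impossible. Otherwise the Claim
for $d=\{(z,\tau)\}$ gives a copy in $G_\xi$, which is also impossible.

Clause (2). Suppose $c$ meets $d$ and lies below its points. If $z$ is
not a point of $d$, then everything lies in $X^r$. So assume that $z$
is a point of $d$. If $d$ is on $E$, use the Claim. If $d$ is on $Q$
and has a point $y\notin E$, then each entry of $c$ is adjacent to both
$y$ and $z$. By (i) and (ii), $c$ lies in $Q$, and we use clause (2)
for $q$. In the remaining case $\rho(d)=0$.

Clause (3) holds by construction. For clause (4), if
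$z\in D^t_\zeta\cap D^t_\iota$, then $z\in D^q_\zeta\cap D^q_\iota$,
and $r$ has the same promise $I\{\zeta,\iota\}$ as $q$.

It remains to check (5) and (6) at each index $\zeta$. There are three
cases.

If $z\in D^t_\zeta$ and $\zeta$ is not exceptional, then the
$\zeta$-part of $t$ is that of $q[z+1]$, and there is nothing to prove.

If $\zeta=\xi$ is exceptional, then (5) is unaffected because $z$ is
the largest point. Suppose $\Sigma^r_\xi(c)$ is defined and $c\cat z$
is critical. By (iii) this promise is already made by $q$, and $q$
supplies the required $Y$.

Finally suppose $z\notin D^t_\zeta$. The only new promises are
$J_\zeta(z)$ and $\Sigma_\zeta(c)$ with $\max c=z$, and they occur only
if $\zeta\in S^q$. Those of the second kind hold vacuously. Let
$x\in D^r_\zeta$ be adjacent to $z$. If $x\notin Q$, then $x\in E$, and
so
$$x\in D^r_\xi\cap D^r_\zeta\su I^q\{\xi,\zeta\}\su X^q,$$
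a contradiction. Hence $x\in D^q_\zeta$, and so $x\in J_\zeta(z)$.
\qed

\begin{theorem}\label{cc}
$\poset_\eta$ has the $\mu^+$-chain condition.
\end{theorem}
\proof
Suppose we are given $\la$ conditions, which we may take to be full.
Since $\mu^{<\mu}=\mu$, we may assume that their point sets form a
$\Delta$-system with root $X^*$, and that their index sets form a
$\Delta$-system with root $R$.

We may further assume that they agree on the following: $u$ and $\rho$
on $X^*$, the maps $g_\xi\res X^*$ for $\xi\in R$, and all promises
whose arguments come from $R$ and $X^*$. Indeed, there are at most
$\mu$ possibilities for these. This follows from the bounds in
Definition \ref{defposet} and the boundedness of the sets
$B_\xi\cap B_\zeta$.

Let $p$ be one of the conditions. Take $\de<\la$ above all points of
$p$ and above $\ep(\xi,\zeta)$ for all $\xi,\zeta\in R$. Let $q$ be
another of the conditions, chosen so that $X^q\cap\de=X^*$. Put
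$$H(\ga)=\bigcup_{\xi\in R}K_\xi(\ga).$$
By (K3), each $z\geq\de$ lies in $B_\xi$ for at most one $\xi\in H(z)$.

We construct a decreasing sequence $r_\ga\leq p$, for
$\de\leq\ga<\la$, such that
\begin{itemize}
\item $X^{r_\ga}\su\ga$ and $r_\ga\leq q[\ga]$, and
\item $r_\ga$ and $q[\ga]$ have the same $\zeta$-part for all
$\zeta\in S^q\sm H(\ga)$.
\end{itemize}

Let $r_\de$ be the union of $p$ and $q[\de]$. Its point set is $X^p$,
and each of its parts is a part of $p$ or of $q[\de]$. Clause (4) holds
for $\xi\in R$ and $\zeta\in S^q\sm R$ because
$D^p_\xi\cap X^*=D^q_\xi\cap X^*$. So $r_\de$ is a condition extending
both.

If $z\notin X^q$, let $r_{z+1}=r_z$. At limit stages take unions. The
sequence changes fewer than $\mu$ times, so these unions are
conditions.

Suppose $z\in X^q$. There is at most one $\xi\in H(z)\cap S^q$ with
$z\in D^q_\xi$. If there is one, use Lemma \ref{basic}(d) to extend
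$r_z$ so that it is informed about
$g^{r_z}_\xi[D^{r_z}_\xi]\cup\{g^q_\xi(z)\}$ at $\xi$. This changes
parts only at indices in $K_\xi(z)\cap\xi$, which by (K1) is a subset
of $H(z)\sm\{\xi\}$. In either case the hypotheses of Lemma
\ref{onepoint} now hold, and that lemma gives $r_{z+1}$ with the
required properties.

Once $\ga$ is above all points of $q$, the condition $r_\ga$ extends
both $p$ and $q$.
\qed

\section{Universal Functions on Successor Cardinals}\label{main}

Let $\theta>\la$ be regular. We will use the following hypothesis.
\begin{itemize}
\item[$(\dagger)$] For every family of fewer than $\theta$ club subsets
of $\la$ there is a club $C$ such that $C\sm C'$ is bounded for each
$C'$ in the family.
\end{itemize}
For $\theta=\la^+$ this holds in ZFC, by diagonal intersection.

\begin{lemma}\label{continue}
Assume $(\dagger)$. Suppose $\eta<\theta$ and that the objects of
section \ref{order} satisfy (K1)--(K4) below $\eta$. Given $G_\eta$ and
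the antichains $W_\eta(a)$, we can choose $B_\eta$ and the sets
$K_\eta(\ga)$ so that (K1)--(K4) hold below $\eta+1$.
\end{lemma}
\proof
For $\de<\la$ let $L(\de)\su\eta$ be the union of the sets $S^w$ with
$w\in W_\eta(a)$ and $a\su\de$. These sets are increasing and
continuous in $\de$, and by Theorem \ref{cc} they have size at most
$\mu$. By (K4) and the normality of the club filter, for each
$\zeta<\eta$ there is a club $C_\zeta$ such that every $\de\in C_\zeta$
satisfies
$$\ep(\iota,\iota')<\de\ \mbox{ and }\ \de\notin N_\iota
\quad\mbox{ for all }\iota,\iota'\in L(\de)\cup\{\zeta\}.$$
Take a club $C$ such that each $C\sm C_\zeta$ is bounded. Using the
chain condition again, shrink $C$ so that for $\de\in C$, $a\su\de$ and
$w\in W_\eta(a)$, the set $X^w$ and the values which $w$ gives to $a^+$
and $G_\eta[a\times a]$ are subsets of $\de$.

Let $B_\eta$ consist of the elements of $C$ which are not limit points
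of $C$, and put
$$K_\eta(\ga)=\{\eta\}\cup\bigcup\{K_\iota(\ga):
\iota\in L(\de)\mbox{ for some }\de\in C\cap(\ga+1)\}.$$
Then (K1) and (K2) hold. The set $N_\eta$ is contained in
$$B_\eta\cup\{z:z\in N_\iota\mbox{ for some }\iota\in L(z)\},$$
so (K4) follows from normality.

For (K3), given $\zeta<\eta$ choose $\ep(\eta,\zeta)\in C$ so that
$C\sm\ep(\eta,\zeta)\su C_\zeta$. Suppose $z\geq\ep(\eta,\zeta)$ and
let $\de=\max(C\cap(z+1))$. Then $\de\in C_\zeta$ and
$$K_\eta(z)\cup K_\zeta(z)=\{\eta\}\cup
\bigcup\{K_\iota(z):\iota\in L(\de)\cup\{\zeta\}\}.$$
The bounds $\ep(\iota,\iota')$ for these $\iota,\iota'$ are below $z$.
So at most one $\xi<\eta$ in this set has $z\in B_\xi$. If
$z\in B_\eta$, then $z=\de$ lies in none of the sets $N_\iota$, and
there is no such $\xi$. Finally, (K3) for the pair $(\eta,\eta)$ is
trivial if $\eta=0$, and otherwise it follows from the case
$(\eta,0)$.
\qed

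\begin{theorem}\label{mainthm}
Suppose $\mu^{<\mu}=\mu$, $\la=\mu^+$, $\theta>\la$ is regular,
$\theta^\la=\theta$, and $(\dagger)$ holds. Then there is a
${<}\mu$-closed, $\mu^+$-cc partial order which forces that
$2^\mu=\theta$ and that for every finite set $\ff'$ of patterns there
is an $\ff'$-universal function on $\la$.
\end{theorem}
\proof
By Lemma \ref{continue} we may construct $\poset_\theta$ with any
choice of the names $G_\xi$. It has size $\theta$, and it is
${<}\mu$-closed and $\mu^+$-cc by Lemma \ref{basic} and Theorem
\ref{cc}. In particular it preserves cardinals and cofinalities.

Each function from $\la\times\la$ to $\la$ in the extension has a name
built from $\la$ conditions, and these lie in some $\poset_\xi$ with
$\xi<\theta$. There are $\theta$ such names. Omitting $\ff$ is absolute,
and the zero function omits $\ff$. So by the usual bookkeeping we can
arrange that every function on $\la\times\la$ in the extension which
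omits $\ff$ is the value of some $G_\xi$.

In the extension let $F$ be the union of the functions $u^p$ for $p$ in
the generic filter. Define $D_\xi$ and $g_\xi$ in the same way. Then
$F$ omits $\ff$, and by Lemma \ref{onto} each $g_\xi$ maps $D_\xi$ onto
$\la$. Choose $h(\al)\in D_\xi$ with $g_\xi(h(\al))=\al$. Then $h$ is
one-to-one, and clause (3) gives
$$G_\xi(\al,\beta)=F(h(\al),h(\beta))\mbox{ for all }\al,\beta<\la.$$
After its points are identified with $\la$, the function $F$ is
$\ff$-universal. Now apply Proposition \ref{single}.

Counting names gives $2^\mu\leq\theta$. The sets $D_\xi$ have size
$\la$, and by Lemma \ref{full} and clause (4) any two of them have
small intersection. Taking a subset of size $\mu$ from each, we get
$\theta\leq\la^\mu=2^\mu$.
\qed

\begin{cor}\label{graphs}
Assume GCH, and let $\mu$ and $\theta>\mu^+$ be regular. There is a
cofinality preserving extension in which $2^\mu=\theta$ and each of the
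following classes has a universal member of size $\mu^+$:
\begin{enumerate}
\item triangle-free graphs,
\item $K_n$-free graphs, for each $n\geq3$,
\item oriented graphs omitting a given finite set of finite tournaments
with at least three vertices.
\end{enumerate}
In particular, it is relatively consistent with ZFC that CH fails and
there is a universal triangle-free graph on $\om_1$.
\end{cor}
\proof
Each class is defined by forbidding finitely many irreducible
structures. So by Proposition \ref{structures} it is enough to arrange
the hypotheses of Theorem \ref{mainthm}. If $\theta=\mu^{++}$, they
already hold.

For larger $\theta$ we use a theorem of Cummings and Shelah
\cite{cush}. Under GCH there is a ${<}\la$-closed, cofinality preserving
forcing after which $2^\la=\theta$ and any fewer than $\theta$
functions from $\la$ to $\la$ are eventually dominated by a single
function. Then $\mu^{<\mu}=\mu$ and $\theta^\la=\theta$. To check
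$(\dagger)$, let $f$ eventually dominate the function
$\al\mapsto\min(C'\sm(\al+1))$ for each $C'$ in the family, and let $C$
be the set of limit ordinals closed under $f$.
\qed

\begin{remark}
The theory of Henson's homogeneous $K_n$-free graph eliminates
quantifiers, and every infinite $K_n$-free graph extends to a model of
it of the same size. So in the extension this theory has a model of
size $\mu^+$ which is universal for elementary embeddings.
\end{remark}

\begin{ques}
If there is a universal graph on $\om_1$, must there be a universal
triangle-free graph on $\om_1$?
\end{ques}

The Claim in Lemma \ref{onepoint} uses the fact that types are
determined by pairs.

\begin{ques}
Is it consistent with the failure of CH that the conclusion of
Proposition \ref{structures} holds at $\om_1$ for finite relational
languages of every arity?
\end{ques}

\section{Nonexistence of Universal Objects}\label{non}

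Theorem \ref{mainthm} does not extend to all infinite sets of patterns,
even if each pattern has three points. The proof adapts the argument of
Kojman and Shelah \cite[Theorem 1.6]{kjsh}, with a strong coloring in
place of their relations of unbounded arity.

Let $\pi_n$ be the symmetric pattern on three points which is $0$ on
the diagonal, has one side of color $2n+1$, and has two sides of color
$2n+2$.

\begin{prop}
If there is a $\{\pi_n:n<\om\}$-universal function on $\om_1$, then CH
holds.
\end{prop}
\proof
Let $F$ be such a function. Say that $x$ is an $n$-neighbor of $v$ iff
$F(x,x)=0$ and $F(x,v)=F(v,x)=2n+2$.

Let $A\su\om$ be infinite. By Todorcevic \cite{todor} there is
$c:[\om_1]^2\to A$ which takes every value on the pairs from any
uncountable set. Define a symmetric function $G$ on the points
$\om_1\cup\{y_n:n\notin A\}$ by
$$G(\al,\beta)=2c\{\al,\beta\}+1\ \mbox{ for }\al\neq\beta,
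\qquad G(y_n,\al)=2n+2,$$
with all other values $0$. It omits every $\pi_n$. Let $h$ embed $G$
into $F$, and take $\de<\om_1$ above all the $h(y_n)$.

Suppose $n\in A$. Since $F$ omits $\pi_n$, each $x$ is an $n$-neighbor
of $h(\al)$ for only countably many $\al$. Hence for all but countably
many $\al$,
$$A=\{n:h(\al)\mbox{ has no $n$-neighbor below }\de\}.$$
So every infinite $A\su\om$ is defined from $F$ and two countable
ordinals by this one formula.
\qed

Shelah's theorem on graphs \cite{sh175a} is not confined to the
cardinal $\mu^+$. For triangle-free graphs there is an obstruction at
larger cardinals. The method of counting invariants is again that of
\cite{kjsh}.

\begin{theorem}\label{larger}
Suppose $\mu$ is infinite, $\nu\geq\mu^{++}$ and $\nu^\mu=\nu$. In any
$\mu^+$-cc extension in which $2^\mu>\nu$, there is no universal
triangle-free graph of size $\nu$.
\end{theorem}
\proof
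Let $T$ be the set of one-to-one maps from $\mu$ to $\nu$ in the ground
model, and work in the extension. For $A\su\mu$ define a graph $M_A$
with vertices $y_\al$ for $\al<\nu$, and $v_s,v'_s$ for $s\in T$. Its
edges are these:
\begin{itemize}
\item $y_\al$ is joined to $v_s$ and to $v'_s$ iff $\al\in s[A]$;
\item $v_s$ is joined to $v'_t$ iff $s[A]\cap t[A]=\emptyset$.
\end{itemize}
This graph is triangle-free and has size $\nu$.

Suppose that $f$ embeds $M_A$ into a triangle-free graph $U$ on $\nu$.
Say that $x<\nu$ \emph{covers} $s$ iff $x$ is joined to both $f(v_s)$
and $f(v'_s)$. If $x$ covers some $t$, fix one such $t$ and let
$b(x)=t[A]$. Otherwise let $b(x)=\emptyset$. Whenever $x$ covers $s$ we
have
$$s[A]\cap b(x)\neq\emptyset,$$
since otherwise $x$, $f(v_s)$ and $f(v'_t)$ would form a triangle.

By the chain condition there is $\Phi:\nu\to[\nu]^{\leq\mu}$ in the
ground model with $\{f(y_\al)\}\cup b(\al)\su\Phi(\al)$ for all $\al$.
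Put $\Psi(\al)=\bigcup_{x\in\Phi(\al)}\Phi(x)$. Hajnal's theorem
\cite{hajnal} says that if $\kappa<\nu$, then a set mapping on $\nu$
with values of size less than $\kappa$ has a free set of size $\nu$.
Applying it in the ground model with $\kappa=\mu^+$, we get $s\in T$
such that $s(j)\notin\Psi(s(i))$ whenever $i\neq j$. We claim that
$$A=\{i<\mu:\mbox{ some }x\in\Phi(s(i))\mbox{ covers }s\}.$$
If $i\in A$, then $x=f(y_{s(i)})$ works. Conversely, suppose that
$x\in\Phi(s(i))$ covers $s$. Then there is $j\in A$ with
$s(j)\in b(x)\su\Psi(s(i))$, and so $j=i$.

Thus $A$ is determined by $U$, the two vertices $f(v_s)$ and $f(v'_s)$,
and the ground model sequence $(\Phi(s(i)):i<\mu)$. For a given $U$
there are only $\nu$ choices of these. So at most $\nu$ of the $2^\mu$
graphs $M_A$ embed into $U$.
\qed

\begin{cor}
In the model of Corollary \ref{graphs}, suppose that $\mu<\nu<2^\mu$
and that $\nu$ has cofinality greater than $\mu$. Then there is a
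universal triangle-free graph of size $\nu$ iff $\nu=\mu^+$.
\end{cor}
\proof
GCH gives $\nu^\mu=\nu$, and the preparatory forcing adds no
$\mu$-sequences. So Theorem \ref{larger} applies to $\poset_\theta$
when $\nu>\mu^+$.
\qed

\begin{ques}
Is it consistent that $2^\om>\om_2$ and there is a universal
triangle-free graph on $\om_2$?
\end{ques}

\end{document}
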